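# Double exponential growth of the perimeter of smooth vortex patches in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a solution of the unforced Euler equations in $\mathbb R^2$, consisting of four disjoint, simply connected $C^\infty$ vortex patches, whose perimeter is at least $\exp(e^{ct})$ at all large times. The boundary curvature also grows double exponentially, and two of the patches approach each other double exponentially fast. The classical upper bounds of Chemin and Bertozzi–Constantin are therefore sharp, up to the value of $c$. The best previous lower bound for the perimeter was linear in time.

## 1. Introduction

Consider the Euler equations in the plane,
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad K(z)=\frac{z^\perp}{2\pi|z|^2}.$$
A *smooth patch solution* is a finite linear combination of indicator functions of bounded $C^\infty$ domains with disjoint closures. By Chemin [4] and Bertozzi–Constantin [2], the boundaries stay smooth and $\|\nabla u(t)\|_\infty\le Ce^{Ct}$. Perimeters, curvatures and inverse mutual distances are at most $\exp(Ce^{Ct})$.

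**Previous lower bounds.**

* *Perimeter.* Choi–Jeong [6] obtained growth over finite times; see also Fan–Guo–Luo [12] for the diameter. Drivas–Elgindi–Jeong [11] proved linear growth for all time for a patch with several components. Brownfield [3] proved it for a simply connected patch. To my knowledge, no superlinear example was known, for any number of patches and any strengths.
* *Curvature and merging.* Kiselev–Li [15] obtained double exponential curvature growth using a solid boundary. Denisov [10] obtained double exponential merging using an imposed external strain.
* *Smooth vorticity.* Kiselev–Šverák [16] proved double exponential gradient growth at the boundary of a disc, and asked whether this rate can occur in the bulk. In the plane, Jeong–Yao–Zhou [14] proved superlinear growth for compactly supported vorticity. Chen–Zhang [5] reached the double exponential rate with non-integrable vorticity and infinite energy.

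Write $z=(x,y)=x+iy$, $z^*=(-x,y)$ and $\mathbb H=\{x>0\}$.

**Theorem.** *There are $\Lambda>0$ and bounded, simply connected $C^\infty$ domains $D_0,\Omega_0$, with disjoint closures contained in $\mathbb H$, such that the Euler solution in $\mathbb R^2$ with initial vorticity*
$$\omega_0=\Lambda(1_{D_0}-1_{D_0^*})-(1_{\Omega_0}-1_{\Omega_0^*})$$
*satisfies, for all sufficiently large $t$,*
$$\operatorname{Per}(\Omega_t)\ge \exp(e^{t/7}),\qquad \max_{\partial\Omega_t}|\mathrm{curvature}|\ge\exp(e^{t/4}),\qquad \operatorname{dist}(\Omega_t,\Omega_t^*)\le\exp(-e^{t/4}).\tag{1}$$

The vorticity is compactly supported, the energy is finite, and there is no wall and no force. The theorem thus answers the patch version of the Kiselev–Šverák question. The construction uses both signs of vorticity and specially chosen data. It does not settle the optimal rate for a single patch or for smooth vorticity.

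**Idea of the proof.** The strong pair $D,D^*$ travels almost steadily and has a hyperbolic stagnation point behind it, as in [7, 14]. We place $\Omega$ next to that point, so that an arc of $\partial\Omega_t$ stays close to the incoming direction. Then $\Omega_t$ nearly fills a quadrant over an exponentially growing number of dyadic scales. This creates the logarithmic strain of [1, 16], with the free arc in the role of the solid wall.

The position of the arc is violently unstable. We determine it by integrating backward from $t=\infty$, as in the Lyapunov–Perron method. The main estimate shows that the resulting initial curve is $C^\infty$. A barrier steers all vorticity leaving the corner into the wake, so none of it returns.

Finally, we plant tiny ripples on the arc, which the flow turns into double exponentially many fingers. Producing length from oscillations along a stable direction is an idea from smooth dynamics [17].

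**Tools.** For $m\in L^1\cap L^\infty(\mathbb H)$, let $u[m]$ be the velocity generated by the odd extension of $m$. It is bounded and has modulus of continuity $C\ell$, where $\ell(s)=s\log(e+1/s)$. We use Osgood's uniqueness lemma, the Gagliardo–Nirenberg product estimates and the Schauder–Tychonoff theorem. We also use the theorem of Coifman–McIntosh–Meyer [8]: the Cauchy integral on a Lipschitz graph is bounded on $L^2$, with norm depending only on the Lipschitz constant.

## 2. The small patch in a given background

Fix $r_1,c_1\in(0,1/4)$; they will be absolute constants. A field $V(z,t)$, $t\ge0$, is *$\lambda$-admissible* if:

* **(V1)** $V$ is continuous, bounded, divergence free and uniformly log-Lipschitz in $z$. Also $V(z^*,t)=V(z,t)^*$ and $V(0,t)=0$.
* **(V2)** On $|z|\le r_1$, $V$ is curl free and $|\nabla V-\lambda\operatorname{diag}(-1,1)|\le\lambda/100$.
* **(V3)** $V_2\ge c_1\lambda$ for $y\ge r_1/2$, and $|V_1|\le c_1^{-1}\lambda(1+|z|)^{-2}$ for $y\ge-1/2$.

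By symmetry, $\nabla V(0,t)=\lambda(t)\operatorname{diag}(-1,1)$ for some $\lambda(t)$.

On $\mathbb H$ we use the coordinates
$$\rho=-\log x,\qquad \sigma=y/x.$$
In Sections 2–4, primes and $\partial^k$ denote derivatives in $\rho$. Put
$$B(t)=B_0e^{t/4},\qquad A=B^{1/2},\qquad \tilde B=1.1B,$$
and define three nested moving intervals
$$Y=[A,B],\qquad J=[A-1,B+1],\qquad Z=[A-3,\tilde B+1].$$
We also need the following subsets of $\mathbb H$:
$$\mathcal C=\{y\ge\min(2x,r_1/2)\},\qquad \mathcal Q(t)=\{\rho\in J,\ |\sigma|\le100\},$$
$$\mathcal R(t)=\mathcal C\cup\{\rho\in Z,\ -\tfrac1{10}\le\sigma\le2\}.$$
Fix a smooth nondecreasing function $\psi$ that vanishes exactly on $(-\infty,0]$ and equals $1$ on $[1,\infty)$.

We choose first an absolute constant $M$, then $\lambda$ large, then $B_0$ large. In Sections 2–4, the constants $c,C,C_k$ may depend on $M$, but not on $\lambda$ or $B_0$.

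### Trial states

A *trial state* is a triple $(F,f,m)$ with these properties:

* $F(\rho,t)$ is defined for $\rho\in\mathbb R$ and is continuous, apart from jumps at positive integer times. The function $f(\rho,t)$ is defined and continuous for $\rho\in J(t)$.
* $-\frac1{10}\le F,f\le4$ and $|F'|,|f'|\le M$. Moreover $f\le\frac1{10}$ on $[2A,B+1]$.
* $m\in C([0,\infty);L^1(\mathbb H))$, with $0\le m\le1$ and $\int m\le1$.

Eventually $m$ will be the patch, $\sigma=f$ an arc of its boundary, and $\sigma=F$ a barrier below it.

Given a trial state, let $\hat m=1_{\{\sigma>f\}}$ in $\mathcal Q(t)$ and $\hat m=m1_{\mathcal R(t)}$ elsewhere. Define the velocity and the strain by
$$U=V-u[\hat m]+u[\hat m](0),\qquad S(\rho,t)=\lambda(t)+\frac2\pi\int_{\mathbb H}\frac{xy}{|z|^4}\,\psi(\rho+\log|z|)\,\hat m\,dx\,dy .$$

**Lemma 1.** *We have $|S'|\le1/\pi$ and $|\partial^kS|\le C_k$ for $k\ge1$. For $\rho\ge0$,*
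$$\frac\lambda2+\frac{(\min(\rho,2B)-A)_+}{100}\le S\le2\lambda+\frac\rho\pi,\qquad S\ge0.31\min(\rho,B)-A.\tag{2}$$
*Every curve with $|\dot\rho-S|\le C$ satisfies*
$$\dot\rho-\dot A\le-A/20\ \text{ on }[A-4,A+A^{1/2}],\qquad \dot\rho\ge0.3B\ \text{ on }[B-1,\infty).\tag{3}$$

Since $\dot B=0.25B$ and $\frac d{dt}\tilde B=0.275B$, such curves can leave $Y,J,Z$ but can never enter them.

*Proof.* A filled sector $\sigma_1<\sigma<\sigma_2$ contributes
$$\frac1\pi\Big(\frac1{1+\sigma_1^2}-\frac1{1+\sigma_2^2}\Big)$$
to $S$ per unit of logarithmic scale. Any density between $0$ and $1$ contributes at most $1/\pi$ in absolute value. This gives the derivative bounds and the upper bound in (2).

On $|\sigma|\le100$ we have $-\log|z|=\rho+O(1)$. The contribution per unit of $\rho$ is at least $0.018$ on $[A,2A]$, at least $0.315$ on $[2A,B]$, and at least $-0.004$ on the rest of $Z$. All other contributions are nonnegative. This gives the lower bounds.

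For $\rho<A-3$ the vorticity lies in $\mathcal C$, so $S(A,t)\le A/(5\pi)+2\lambda$. Hence $S\le0.07A$ on $[A-4,A+A^{1/2}]$, while $\dot A=A/8$. Together with (2), this proves (3). ∎

**Lemma 2.** *For $|z|\le r_1$,*
$$|U(z)-S(-\log|z|)z^*|\le(C+\lambda/50)|z|.\tag{4}$$
*The term $\lambda/50$ can be omitted if $|z|\le r_1/\lambda$. For $\rho\ge A(0)-5$ and $|\sigma|\le100$, the trajectories of $U$ satisfy*
$$\dot\rho=S+a,\qquad\dot\sigma=2S\sigma+b,\tag{5}$$
*where $e=(a,b)$ is bounded by $C$ and has modulus of continuity $C\ell$ in $(\rho,\sigma)$.*

*Proof.* This is the usual decomposition behind the key lemma of [16]. For points at distance comparable to $r$ from the origin, split the vorticity at a large fixed multiple of $r$.

The inner part generates a velocity of size $O(r)$, with modulus $Cr\ell(\cdot/r)$. The outer part generates a harmonic field with second derivatives $O(1/r)$. By oddness, its contribution to the gradient of $U$ at the origin is $(S(-\log r)-\lambda(t)+O(1))\operatorname{diag}(-1,1)$.

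By (V2), $V-\lambda(t)z^*$ is at most $\lambda|z|/50$, and its gradient is $O(\lambda|z|)$. The assertions follow from $\dot\rho=-U_1/x$ and $\dot\sigma=(U_2-\sigma U_1)/x$. ∎

Write $e_f(\rho,t)=e(\rho,f(\rho,t),t)=(a_f,b_f)$, and similarly for other graphs.

**Lemma 3.** *Let $I$ be an interval with $|I|\le1$ whose concentric double $2I$ lies in $J(t)$. For $k\ge2$,*
$$\|e_f'\|_{L^\infty(I)}\le C\log\big(2+|I|^{-1}+\|f''\|_{L^2(2I)}\big),\tag{6}$$
$$\|\partial^ke_f\|_{L^2(I)}\le C_k\big(1+\|e_f'\|_{L^\infty(I)}\big)\big(|I|^{3/2-k}+\|\partial^kf\|_{L^2(2I)}\big).\tag{7}$$

*Proof.* Let $\rho_0$ be the centre of $I$, and dilate space by $e^{\rho_0}$. The arc becomes the Lipschitz graph $z(\rho)=e^{\rho_0-\rho}(1+if(\rho))$. Let $U^\circ$ be the dilated field $U-S(\rho_0)z^*$.

Just below the arc, $\overline{U^\circ}$ is holomorphic. Call its derivative $\Theta$. Apply Green's formula to the vorticity in the cell $\{\rho\in2I,\ f<\sigma<f+|I|\}$. This gives, with a sign depending on orientation,
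$$\Theta(z)=\pm\frac1{4\pi}\int_{z(2I)}\frac{\varphi\,\tau}{z-\zeta}\,d\zeta+H(z),\qquad \tau=\frac{\overline{z'}}{z'}.$$
Here $\varphi$ is a cutoff supported in $2I$ and equal to $1$ on $\frac32I$. The function $H$ is holomorphic within distance $c|I|$ of $z(I)$. The splitting in Lemma 2 gives $|H|\le C\log(2/|I|)$ and $|H^{(j)}|\le C_j|I|^{-j}$ for $j\ge1$.

On the arc, $(\overline{U^\circ}\circ z)'=z'\Theta$, and
$$a_f=-U^\circ_1/x+S(\rho_0)-S,\qquad b_f=(U^\circ_2-fU^\circ_1)/x+2(S(\rho_0)-S)f.\tag{8}$$
Thus $1+|e_f'|$ and $1+|\Theta|$ are comparable.

Split the Cauchy integral at distance $d=\frac14\min(|I|,(1+\|f''\|_{L^2(2I)})^{-2})$ from the evaluation point. The near part is $O(1)$, because the $C^{1/2}$ seminorm of $\tau$ is $O(d^{-1/2})$. The far part is $O(\log(1/d))$. This proves (6).

For (7), rescale $I$ to unit length. Put $j=k-1$ and $X=1+\|z'\|_{H^j(2I)}$. The operator $\mathsf D=(z')^{-1}\partial$ commutes with the Cauchy integral. So [8] and the product estimates give $\|\mathsf D^j\Theta\|_{L^2(I)}\le C_jX$.

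The difference $\partial^j\Theta-(z')^j\mathsf D^j\Theta$ is a sum of terms containing one factor $\partial^i\Theta$, with $1\le i<j$, and derivatives of $z'$ of total order $j-i$. By Gagliardo–Nirenberg, each has $L^2(I)$ norm at most
$$C_j\|\Theta\|_{H^j(I)}^{i/j}\big(\|\Theta\|_{L^\infty(I)}X\big)^{1-i/j}.$$
Young's inequality gives $\|\Theta\|_{H^j(I)}\le C_j(1+\|\Theta\|_{L^\infty(I)})X$. Scaling back and using (8) proves (7). ∎

## 3. The fixed point map

### Definition

Put
$$\nu=\exp(-B^{4/5}),\qquad \mu=B^{-1}\psi(A-\rho)+\nu\,\psi(\rho-B),\qquad\chi=\psi(\rho-A+3)\,\psi(\tilde B+1-\rho).$$
Thus $\mu$ vanishes exactly on $Y$. The cutoff $\chi$ is supported in $Z$ and equals $1$ on $[A-2,\tilde B]$.

Let $G=F+\chi_1(f-F)$, where $\chi_1=\psi(2(\rho-A+1))\,\psi(2(B+1-\rho))$. Then $G=f$ within distance $1/2$ of $Y$, and $G=F$ outside $J$. We mollify the trace on $G$, but only outside $Y$:
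$$\tilde e(\rho)=(\tilde a,\tilde b)=\int e_G\big(\rho+\mu(\rho)^2s\big)\,\psi'(s)\,ds.$$
By Lemma 2,
$$|\tilde e|\le C,\qquad|\tilde e-e_G|\le C\ell(\mu^2),\qquad\tilde e=e_f\ \text{ on }Y.\tag{9}$$

Fix $\phi\in C_c^\infty(2,5)$ with $0\le\phi\le1$ and $\phi=1$ on $[3,4]$. The ripples are
$$\kappa_n(\rho)=d_n\,\phi(\rho-B(n))\sin^2(\rho/d_n),\qquad d_n=\nu(n)^{1/2},\quad n\ge1.$$

We define a new state $(F_+,f_+,m_+)=\mathcal T_V(F,f,m)$ in three steps.

**The barrier.** Solve, backward in time,
$$\partial_tF_++(S+\chi\tilde a)F_+'=2SF_++\chi(\tilde b-\mu)-6(1-\chi)S,\qquad F_+(n^-)=F_+(n^+)+\kappa_n.\tag{10}$$
We impose $F_+(T)=3$ and let $T\to\infty$. The limit is given along characteristics by
$$F_+(t)=\int_t^\infty e^{-2\int_t^sS}\big[6(1-\chi)S-\chi(\tilde b-\mu)\big]\,ds+\sum_{n>t}e^{-2\int_t^nS}\kappa_n.\tag{11}$$
By (3), $F_+=3$ outside $Z$, and each characteristic meets at most one ripple.

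**The arc.** Solve, forward in time on $J$,
$$\partial_tf_++(S+a_f)f_+'=2Sf_++b_f,\qquad f_+(0)=F_+(0).\tag{12}$$
By (3), no boundary data are needed. Equations (10) and (12) coincide on $Y$, which characteristics cannot enter. Hence $f_+=F_+$ on $Y$.

**The patch.** Fix a smooth convex domain $\mathcal O$ with
$$Z(0)\times(0,200)\subset\mathcal O\subset(A(0)-4,\tilde B(0)+2)\times(0,201).$$
Let
$$\Omega_0=\{z\in\mathbb H:(\rho,\sigma-F_+(\rho,0))\in\mathcal O\}.$$
Let $m_+(t)$ be the indicator function of the image of $\Omega_0$ under the flow of $U$. Note that $|\Omega_0|\le Ce^{-2A(0)}$.

### Norms

Put
$$\alpha=B^{-1/10},\qquad L=\log B+\alpha(\rho-A)_+,\qquad\mathcal D_0=(\rho-A)_++\alpha A.$$
The quantity $L$ will bound the error terms, and $\mathcal D_0$ measures the damping available in (10). We have $L\le\alpha\mathcal D_0$.

For each $k\ge2$ we fix below a large $p=p_k\ge2k$ and then a small $\eta=\eta_k$, both depending only on $k$ and $M$. Since $\alpha(t)\to0$, there is a continuous, compactly supported function $\gamma_k(t)\ge0$ such that
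$$\mathcal D:=\mathcal D_0+\gamma_k\ge L/\eta\quad\text{on }[A-4,\tilde B+2].\tag{13}$$
For $B_0$ large we can and do take $\gamma_2=0$. Define
$$\delta=\frac1{1+\max\gamma_k},\qquad h=h_k=\Big(1-\frac{\operatorname{dist}(\rho,Y)}\delta\Big)_+,\qquad w=B^{-10k}\exp\Big(\int_0^t\gamma_k-2\alpha(\rho-A)\Big),$$
$$\mathcal N_k(f)=\sup_t\int wh^p|\partial^kf|^2\,d\rho+\iint w\mathcal Dh^{p-1}|\partial^kf|^2\,d\rho\,dt.$$
Note that $h_k\le h_2$.

We give trial states the topology of locally uniform convergence of $F$ and $f$ on each time interval $[n,n+1]$, and of convergence of $m$ in $C_{\rm loc}([0,\infty);L^1)$.

**Proposition 4.** *There are constants $K_k$, with $K_2=1$, such that for every $\lambda$-admissible $V$ the map $\mathcal T_V$ preserves the set*
$$\mathcal K=\{\text{trial states with }\mathcal N_k(f)\le K_k\text{ for all }k\ge2\}.$$
*This set is nonempty, closed and convex, and $F_+(\cdot,0)\in C^\infty$ for every state in it. When $V$ ranges over admissible fields with common bounds in (V1), with the locally uniform topology, the map is jointly continuous and has relatively compact image.*

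*Proof.* The set $\mathcal K$ contains $(0,0,0)$. It is convex, and it is closed by weak lower semicontinuity.

Take a state in $\mathcal K$. From $\mathcal N_2(f)\le1$ and (6),
$$|e_f'|\le C\big(L+\log(1/h_2)\big)\ \text{ on }J,\qquad|\tilde e'|\le CL\ \text{ on }Z.\tag{14}$$
Within distance $1/4$ of $Y$, the second bound follows from the first. Elsewhere, the log-Lipschitz bound for $e_G$ gives $|\tilde e'|\le C\log(1/\mu)\le CL$.

**Step 1: heights.** In (11), the term containing $1-\chi$ lies in $[0,3]$. The other terms total $O(1/\lambda)$.

A characteristic starting in $[2A,B+1]$ accumulates $\int S\ge cA$ before it reaches $\{\chi<1\}$. Indeed, either $\rho$ increases by $cB$, or $\rho/A$ decreases from $2$ to $3/2$. The latter takes time at least $c$, during which $S\ge A/200$. Therefore
$$-\tfrac1{50}\le F_+\le3+\tfrac1{50},\qquad F_+\le\tfrac1{25}\ \text{ on }[2A,B+1].$$

By (2) and (3), a characteristic of (12) crosses $J\setminus Y$ in time $O(1/A)$, with $\int S\le7$. Along it, $\frac d{dt}(f_+-F_+)=2S(f_+-F_+)+O(1+|F_+'|)$. With the slope bound proved next, this gives $|f_+-F_+|\le C/A$. So the height constraints are preserved.

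**Step 2: slopes.** Along a characteristic of (10) in $Z$,
$$\tfrac d{dt}F_+'=(2S+O(L))F_+'+6\chi'S+O(L).$$
For $\rho\ge A+A^{1/2}$, (2) gives $CL\le S/2$. The interval $[A-3,A+A^{1/2}]$ is crossed at most once, in time $O(A^{-1/2})$. During that crossing,
$$\int CL\,dt\le C(A^{-1/2}\log B+\alpha)\le1.$$
Integrating backward gives $|F_+'|\le M_0$, where $M_0$ depends only on $\psi$ and $\phi$.

In $J\setminus Y$, the slope $f_+'$ obeys the analogous equation, without the term $6\chi'S$ and with $L+\log(1/h_2)$ in place of $L$. By (3), the error coefficients integrate to at most $1$ during the crossing. So $|f_+'|\le e^{15}(M_0+1)$. This absolute number is our choice of $M$.

**Step 3: the sources in the Sobolev estimates.** We work with the problems truncated at a finite time $T$. For these, too, $|F_+|,|f_+|\le4$ and $|F_+'|,|f_+'|\le M$. Our bounds will be independent of $T$, so they pass to the limit.

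The constants $C_k$ below may depend on $p$, but **not** on $\eta$, $\gamma_k$ or $\delta$. We write $P_k$ for finite constants that may depend on all fixed parameters, but not on the state, $V$ or $T$.

Cover $\{h>0\}$ by Whitney intervals $I$ of length at most $1$, whose doubles have bounded overlap. Then $|I|\ge c\delta h$, and each of $w,\mathcal D,L,h$ is comparable to a constant on $2I$. By (13) and (14), $1+|e_f'|\le C\eta\mathcal D/h$. Summing (7) gives
$$\iint w\mathcal D^{-1}h^{p+1}|\partial^ke_f|^2\le C_k\eta^2\mathcal N_k(f)+P_k.\tag{15}$$
We also claim that
$$\iint_{\rho\in Z}w\mathcal D^{-1}|\partial^k\tilde e|^2\le C_k\eta^2\mathcal N_k(f)+P_k.\tag{16}$$
Within distance $\delta/4$ of $Y$, the mollifier samples only $e_f$, at points where $h\ge1/2$. Its changes of variable have derivatives bounded by $C_k$ and Jacobian close to $1$. So this part of (16) follows from (15).

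Farther from $Y$, we put all derivatives on the mollifier. This gives $|\partial^k\tilde e|\le C_{k,\delta}B^{2k}$ on the left of $Y$, and $|\partial^k\tilde e|\le C_{k,\delta}\nu^{-2k}$ on the right. The factor $B^{-10k}$ in $w$ absorbs the first bound. The second is absorbed because
$$e^{-2\alpha(\rho-A)}\nu^{-4k}\le\exp(-B^{9/10}+4kB^{4/5})\quad\text{for }\rho\ge B.$$
For the same reason, the numbers $j_n=(\int w|\partial^k\kappa_n|^2d\rho)^{1/2}$ satisfy $\sum j_n\le P_k$. Since $\gamma_2=0$, these estimates also show that $P_2\to0$ as $B_0\to\infty$.

**Step 4: the backward estimate.** If $\partial_tq+vq'=2Sq+r$ and $W$ is a weight, then
$$\partial_t(Wq^2)+(vWq^2)'=\Big(4S+v'+\frac{\partial_tW+vW'}W\Big)Wq^2+2Wqr.\tag{17}$$
Take $q=\partial^kF_+$, $v=S+\chi\tilde a$ and $W=w$. By (2) and (13), for $\eta$ small the coefficient in parentheses is at least
$$3S+\gamma_k+\alpha A/4-C_kL\ge\mathcal D/50\quad\text{on }Z.$$
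On unit intervals in $Z$, the product estimates and Step 2 give
$$\|r\|_{L^2}\le C_k\big(L\|q\|_{L^2}+\|\partial^k\tilde e\|_{L^2}+B\big).$$

Let $\mathcal E=\sup_t\int wq^2+\iint w\mathcal Dq^2$. Let $\mathcal F$ be the total flux of $wq^2$ out of $Y$ through its two moving endpoints; it is nonnegative by (3).

Integrate (17) backward from $T$, first over the whole line and then over the complement of $Y$. In the second integration $\mathcal F$ has the same sign as the damping term. The jump of $\int wq^2$ at time $n$ is at most $2\mathcal E^{1/2}j_n+j_n^2$. By Cauchy–Schwarz and (16),
$$\mathcal E+\mathcal F\le C\iint w\mathcal D^{-1}r^2+P_k\le C_k\eta^2\big(\mathcal E+\mathcal N_k(f)\big)+P_k.$$
For small $\eta$ we conclude that
$$\mathcal E+\mathcal F\le C_k\eta^2\mathcal N_k(f)+P_k.\tag{18}$$
In particular, $F_+(\cdot,0)$ is $C^\infty$.

**Step 5: the forward estimate.** On $Y$ we have $f_+=F_+$. It remains to treat the two collars $\{0<h<1\}$. Use (17) with $q=\partial^kf_+$, $v=S+a_f$ and $W=wh^p$.

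Let $v_*=A$ in the left collar and $v_*=B$ in the right one. By (3), $\partial_th+vh'\le-v_*/(20\delta)$. Also $\mathcal D\le Cv_*/\delta$. So the coefficient in (17) is at most
$$C\big(v_*+\gamma_k+\log(1/h)\big)-\frac{p\,v_*}{20\,\delta h}\le-\frac{\mathcal D}h,$$
once $p$ is large, independently of $\delta$.

On each Whitney interval,
$$\|r\|_{L^2(I)}\le C_k\frac Lh\big(\|q\|_{L^2(I)}+|I|^{3/2-k}\big)+C_k\|\partial^ke_f\|_{L^2(I)}.$$
The initial energy is at most $\mathcal E$, and the incoming flux is $\mathcal F$. Integrating (17) forward and using (15) and (18), we obtain
$$\mathcal N_k(f_+)\le C(\mathcal E+\mathcal F)+C\iint w\mathcal D^{-1}h^{p+1}r^2\le C_k\eta^2\big(\mathcal N_k(f_+)+\mathcal N_k(f)\big)+P_k.$$
To justify absorbing $\mathcal N_k(f_+)$, first run this step with $\delta$ slightly decreased. On the smaller collars the coefficients of (12) are bounded in $H^k$ on $[0,T]$, so the norm is finite. Then apply Fatou's lemma.

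For small $\eta$ this yields $\mathcal N_k(f_+)\le\frac12\mathcal N_k(f)+P_k$. Take $B_0$ so large that $P_2\le1/2$, and set $K_k=2P_k$ for $k>2$. No condition on $B_0$ arises from $k>2$.

**Step 6: continuity and compactness.** If the states and backgrounds converge, then $\hat m$ converges in $C_{\rm loc}L^1$. So $U,S,e_f,\tilde e$ converge locally uniformly. By Osgood uniqueness, all characteristics converge, and hence so do the outputs.

On bounded time intervals, the outputs $F_+,f_+$ are uniformly Lipschitz between integer times. The area-preserving flows of $U$ and their inverses are equicontinuous. Arzelà–Ascoli gives relative compactness. ∎

## 4. Fixed points and their growth

**Proposition 5.** *Let $V$ be $\lambda$-admissible, and let $(F,f,m)\in\mathcal K$ be a fixed point of $\mathcal T_V$. Write $m(t)=1_{\Omega_t}$. Then $\Omega_0$ is a simply connected $C^\infty$ domain compactly contained in $\mathbb H$, and $\hat m=m$. Moreover $\Omega_t\subset\mathcal R(t)$, the bounds (1) hold, and*
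$$\int_{\Omega_t}\frac{x}{(1+|z|)^3}\,dx\,dy\le C\lambda|\Omega_0|^{1/2}(1+t)^{-3}.\tag{19}$$

*Proof.* The domain $\Omega_0$ is the image of $\mathcal O$ under a smooth diffeomorphism $\mathbb R^2\to\mathbb H$.

**Step 1: the patch inside $\mathcal Q$.** At a fixed point, (12) says that the graph $\sigma=f$ consists of trajectories of (5). By (3) and (5), trajectories cross all four sides of $\mathcal Q(t)$ strictly outward. So a particle in $\mathcal Q(t)$ has been in $\mathcal Q$ since time $0$, and it has never crossed the graph. Hence $m=1_{\{\sigma>f\}}$ in $\mathcal Q(t)$.

**Step 2: the barrier.** The set $\mathcal C$ is forward invariant. On its boundary piece $y=2x$, (4) and $S\ge\lambda/2$ give
$$\tfrac d{dt}(y-2x)\ge2\lambda x-5(C+\lambda/50)x>0.$$
On $y\ge r_1/2$ we have $\dot y\ge c_1\lambda-C$. The same estimates show that
$$\dot y\ge\min(y,1)\quad\text{in }\mathcal C.\tag{20}$$

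For a particle with $\rho\in Z$ and $|\sigma|\le100$, define its *gap* by $g=\sigma-F(\rho,t)$. Between integer times $F$ is $C^1$, and (5) and (10) give
$$\dot g=2Sg+\chi\big[\mu+(b-\tilde b)-(a-\tilde a)F'\big]+(1-\chi)\big[6S+b-aF'\big].\tag{21}$$
The last bracket is positive, since $\lambda$ is large. At time $n$ the gap jumps up by $\kappa_n\ge0$.

Suppose the particle lies on the graph of $f$, or has $\rho\notin J$. Then $|\sigma-G|\le|g|$. By (9), the first bracket in (21) lies in
$$\big[\mu/2-C\ell(|g|),\ 2\mu+C\ell(|g|)\big].\tag{22}$$
By Osgood's lemma, the inequality $g\ge0$ is preserved for such particles. In particular, $f\ge F$ on $J$.

Now follow any particle of $\Omega_0$ until it enters $\mathcal C$. Initially $g\ge0$. While $\rho\in J$, it lies above $f\ge F$. After leaving $J$ it cannot return, and $g\ge0$ persists. So $\sigma\ge F\ge-1/10$. Since $F=3$ outside $Z$, the particle cannot leave $Z$ before entering $\mathcal C$. Therefore $\Omega_t\subset\mathcal R(t)$, and $\hat m=m$.

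**Step 3: escape to the wake.** By (20), a particle in $\mathcal C\cap\{y\ge e^{-s}\}$ at time $s$ has $y\ge s$ at time $3s$. For $s\ge C$, the rest of $\mathcal R(s)$ lies in a disc of radius $Ce^{-s}$. Hence
$$|\Omega_t\cap\{y<t/3\}|\le\min(|\Omega_0|,Ce^{-2t/3}).\tag{23}$$
Antisymmetry of the kernel gives $\int m\,u_1[m]=0$. Thus, by (V3) and (23),
$$\frac d{dt}\int_{\Omega_t}x=\int_{\Omega_t}V_1\le C\lambda|\Omega_0|^{1/2}(1+t)^{-2}.$$
So $\int_{\Omega_t}x\le C\lambda|\Omega_0|^{1/2}$ for all $t$. Together with (23), this proves (19).

**Step 4: merging and curvature.** The boundary point with $\rho=B(t)$ and $\sigma=f$ has $x=e^{-B}$. Hence $\operatorname{dist}(\Omega_t,\Omega_t^*)\le2e^{-B}$.

At this point $|dy/dx|=|f-f'|\le M+4$. If the curvature were everywhere below $ce^{B}$, with $c$ small, the boundary would continue across $x=0$. This is impossible. The last two bounds in (1) follow.

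**Step 5: peaks and valleys.** Fix a large integer $n$. Put
$$N=B(n),\qquad\beta=N^{4/5},$$
so that $\nu(n)=e^{-\beta}$ and $d_n=e^{-\beta/2}$.

For $s\in[n-200/N,n]$, consider the particle on the graph of $f$ that crosses $\rho=B$ at time $s$. Its gap is then $0$. As $s$ varies, these particles parametrize an arc of the boundary injectively.

While $|t-n|\le1$, $\rho\in[B,\tilde B]$ and $g\le10$, we have $S\asymp N$. Also $\ell(g)\le C\beta g+\ell(\nu^2)$. So (21) and (22) give
$$\dot g=(2S+O(\beta))g+O(\nu),\qquad\text{and}\qquad\dot g\ge Sg+\nu/4\ \text{ if }\rho\ge B+1.\tag{24}$$

By (3), the values of $\rho$ on our arc at time $n$ cover $[N+3,N+4]$. By (24), the particles with $\rho$ in this range have $g(n^-)\asymp e^{-\beta}/N$.

By the intermediate value theorem, the arc contains at least $1/(4d_n)$ disjoint subarcs, each joining two particles in this range of the following kinds:

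* a *valley*, where $\kappa_n=0$ and so $g(n^+)\asymp e^{-\beta}/N$;
* a *peak*, where $\kappa_n=d_n$ and so $g(n^+)\asymp e^{-\beta/2}$.

We show that the endpoints of each such subarc separate.

**Step 6: stretching.** For either endpoint, let $t_*$ be the first time at which $g=10$. By (24), $g\ge cN^{-1}e^{-\beta}e^{cN(t-n)}$ until then. Therefore
$$t_*-n\le C\beta/N,\qquad\rho\le N+C\beta<\tilde B\ \text{ on }[n,t_*],\qquad\int_n^{t_*}\nu/g\le C.$$
From time $t_*$ on, the particle is in $\mathcal C$.

Define its logarithmic height $\xi$ by $\xi=\rho-\log g$ on $(n,t_*]$. Afterwards let $\xi=-\log y+\text{const}$, where the constant makes $\xi$ continuous and is $O(1)$.

Before $t_*$ we have $|\xi-\rho|\le2\beta$. So (5), (24) and $|S'|\le1/\pi$ give $\dot\xi=-S(\xi,t)+O(\beta+\nu/g)$. After $t_*$ we use (4). As long as $|z|\le r_1/\lambda$, we obtain
$$\dot\xi=-S(\xi,t)+O(1)+\mathrm{err}(t),\qquad\int|\mathrm{err}|\le C\beta^2/N=CN^{3/5},\tag{25}$$
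with $\mathrm{err}$ supported in $[n,n+1]$. Initially $\xi=N+O(\beta)$.

Let $t=n+\tau$, where $0\le\tau\le\log N+2$. The upper bound in (2) gives $\xi\ge cNe^{-\tau/\pi}-C\lambda\ge N^{1/2}$. So (25) is valid throughout this range.

Also $\xi\le N+C\beta\le1.01B(t)$. Hence (2) gives $S(\xi,t)\ge0.3\xi-A(t)$, and
$$\xi(n+\tau)\le CNe^{-0.3\tau}+CN^{1/2}e^{\tau/8}.\tag{26}$$

The difference $\Delta=\xi_{\rm valley}-\xi_{\rm peak}$ starts above $\beta/2-C$. Since $|S'|\le1/\pi$ and $N^{3/5}\ll\beta$, (25) gives $\Delta(n+1)\ge c\beta$. After time $n+1$ we have $\dot\Delta\ge-\Delta/\pi-C$ while $\Delta>0$. Thus
$$\Delta(n+\tau)\ge cN^{4/5}e^{-\tau/\pi}-C.\tag{27}$$

Now take $\tau\in[\log N,\log N+2]$. By (26), $y_{\rm peak}\ge\exp(-CN^{7/10})$. By (27), and since $4/5>1/\pi$, we have $y_{\rm valley}\le y_{\rm peak}/2$. Summing over the subarcs,
$$\operatorname{Per}(\Omega_t)\ge\tfrac18\exp\big(\tfrac12N^{4/5}-CN^{7/10}\big)\ge\exp\big(\tfrac13N^{4/5}\big).$$
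This holds for $t\in\frac54n+\log B_0+[0,2]$. These intervals cover all large times, and on them $N^{4/5}\ge ce^{4t/25}$. Since $4/25>1/7$, the perimeter bound in (1) follows. ∎

## 5. The travelling pair under a decaying perturbation

We now produce the background from actual patches. Small travelling pairs of patches were constructed in [13]. We solve backward in time near such a pair, a strategy used for other vortex pairs in [9].

Let $\mathbb D=\{|z-1|<1/4\}$. For $T<\infty$, let $\mathcal B_T$ be the convex set of continuous fields $E$ on $\overline{\mathbb D}\times[0,\infty)$ that are curl free and divergence free in $\mathbb D$, vanish for $t\ge T$, and satisfy
$$|E(z,t)|\le\mathsf e(t):=\delta_*(1+t)^{-3}.$$

**Proposition 6.** *Given $\Gamma>0$ and $\varepsilon_0\in(0,1/10)$, there are $\varepsilon\in(0,\varepsilon_0)$, $\delta_*>0$ and times $t_k$, with $t_2=0$, such that the following holds for $\Lambda=\Gamma/(\pi\varepsilon^2)$.*

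*For every $T$ and $E\in\mathcal B_T$ there are domains $D_t\subset\{|z-1|<2\varepsilon\}$, $t\ge0$, star-shaped about $1$ and of area $\pi\varepsilon^2$, which are transported by*
$$\Lambda u[1_{D_t}]+(0,\mathsf c(t))+E,\qquad\text{where }\ |\mathsf c(t)-\Gamma/4\pi|\le\varepsilon_0\Gamma.$$
*The speed $\mathsf c(t)$ is a continuous function of $(D_t,E(t))$, and $D$ depends continuously on $E$. For each $k\ge2$, the radial function of $\partial D_t$ is bounded in $H^k$ for $t\ge t_k$, uniformly in $T$ and $E$.*

*Proof.* We choose $\mathsf c(t)$ so that the mean vertical velocity over $D_t$ vanishes. The patch $D_t$ induces no mean velocity on itself. Its mirror image contributes $-\Gamma/4\pi+O(\varepsilon\Gamma)$. This gives the bound on $\mathsf c$.

Put $z=1+\varepsilon X$, and rescale time so that the vorticity is $1$. Since $\varepsilon$ is fixed before $\delta_*$, this only changes constants in the bound for $E$. We keep the name $\mathsf c$ for the rescaled speed. Write the boundary as $X(\theta)=(1+2R(\theta))^{1/2}e^{i\theta}$. If $\Psi$ is the total stream function, then
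$$\partial_tR=-\partial_\theta[\Psi(X(\theta))]=\mathsf b-\mathsf a\,\partial_\theta R,\tag{28}$$
where $\mathsf a$ and $\mathsf b$ are the values of $\dot\theta$ and $\frac d{dt}|X|^2/2$ on the boundary.

The boundary velocity is a smooth function of the curve, from $H^k$ to $H^k$, for $k\ge2$. Indeed, as in Lemma 3, the tangential derivative of its singular part is given by a Cauchy integral of $\overline{X_\theta}/X_\theta$. The Cauchy integral depends analytically on a Lipschitz curve near the circle, and it commutes with $X_\theta^{-1}\partial_\theta$. So contour dynamics is an ODE in $H^k$. This gives local existence, uniqueness and continuous dependence.

**The steady pair.** Take $E=0$. The Green function in the variable $X$ is, up to a constant,
$$\mathcal G(X,X')=\tfrac1{2\pi}\log|X-X'|-\tfrac1{2\pi}\log|2+\varepsilon(X+\overline{X'})|.$$
At $\varepsilon=0$, $R=0$, $\mathsf c=0$, the linearization of $\partial_\theta[\Psi(X(\theta))]$ sends $\cos j\theta$ to $-\frac{j-1}2\sin j\theta$. It sends the unit variation of $\mathsf c$ to $-\sin\theta$.

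The implicit function theorem gives a steady solution $(R_\varepsilon,\mathsf c_\varepsilon)$, where $R_\varepsilon$ is even, contains only modes $j\ge2$, and tends to $0$ in $H^2$. Its angular velocity $\mathsf a_\varepsilon$ tends to $1/2$ uniformly. Iterating $\partial_\theta R_\varepsilon=\mathsf b_\varepsilon/\mathsf a_\varepsilon$ shows that $R_\varepsilon\in C^\infty$.

**The perturbation.** Set $R=R_\varepsilon$ for $t\ge T$, and solve (28) backward. The difference $\zeta=R-R_\varepsilon$ has mean zero and satisfies
$$\partial_t\zeta=-\partial_\theta\mathcal L\zeta-(\mathsf c-\mathsf c_\varepsilon)\zeta_0+n_1\partial_\theta\zeta+n_2,$$
where $\zeta_0=\partial_\theta\operatorname{Re}X_\varepsilon$ and
$$\mathcal L\zeta=\mathsf a_\varepsilon\zeta+\int\mathcal G(X_\varepsilon(\theta),X_\varepsilon(\theta'))\zeta(\theta')\,d\theta'.$$
Write $\|\cdot\|_k$ for the $H^k$ norm. While $\|\zeta\|_k$ is small,
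$$|\mathsf c-\mathsf c_\varepsilon|\le C(\|\zeta\|_0+\mathsf e),\qquad\|n_1\|_k\le C_k(\|\zeta\|_k+\mathsf e),\qquad\|n_2\|_k\le C_k(\|\zeta\|_k^2+\mathsf e).$$

**The $L^2$ estimate.** The operator $\mathcal L$ is symmetric. Vertical translates of the steady pair are steady, so $\mathcal L\zeta_0$ is constant. Consequently
$$\Big|\frac d{dt}\langle\mathcal L\zeta,\zeta\rangle\Big|\le C\|\zeta\|_0(\mathsf e+\|\zeta\|_2^2).$$
As $\varepsilon\to0$, the form $\langle\mathcal L\zeta,\zeta\rangle$ on mean-zero functions converges in norm to that of the multiplier $\frac12(1-1/|j|)$. This is coercive except on the modes $j=\pm1$.

Those modes are controlled by the moment $\int_DX=\frac13\int(1+2R)^{3/2}e^{i\theta}d\theta$. Its imaginary part is constant, by the choice of $\mathsf c$. Its real part changes at rate $O(\mathsf e)$, because $\int_Du_1[1_D]=0$. Hence
$$|\hat\zeta(\pm1)|\le C(\|R_\varepsilon\|_\infty+\|\zeta\|_\infty)\|\zeta\|_0+C\int_t^\infty\mathsf e,$$
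where the first constant is absolute. Fixing $\varepsilon$ small, we obtain
$$\|\zeta(t)\|_0^2\le C\int_t^T\|\zeta\|_0(\mathsf e+\|\zeta\|_2^2)+C\Big(\int_t^\infty\mathsf e\Big)^2.\tag{29}$$

**Higher norms.** Use the variable $s$ with $ds=d\theta/\mathsf a_\varepsilon$, of period $s_0$, and the unknown $\tilde\zeta=\mathsf a_\varepsilon\zeta$. The term $-\partial_\theta\mathcal L\zeta$ becomes $-\partial_s(\tilde\zeta+\int\mathcal G\tilde\zeta\,ds')$. Here $\mathcal G$ equals $\frac1{2\pi}\log|\sin(\pi(s-s')/s_0)|$ plus a smooth kernel.

So this operator is a skew-adjoint Fourier multiplier plus a smoothing operator. In the energy identity for $\partial_s^k\tilde\zeta$, move all derivatives onto the smooth kernel and onto $\zeta_0$. This gives
$$\|\zeta(t)\|_k^2\le C_k\|\zeta(t)\|_0^2+C_k\int_t^T\big(\|\zeta\|_0^2+\mathsf e\|\zeta\|_k+\|\zeta\|_k^3\big).\tag{30}$$

**Closing the estimates.** Assume $\|\zeta\|_2^2\le\mathsf e$ on $[t,T]$. Then (29) gives $\|\zeta\|_0\le C\delta_*(1+t)^{-2}$, and (30) gives $\|\zeta\|_2^2\le C\delta_*^{1/2}\mathsf e$. For small $\delta_*$ this improves the assumption, so the solution extends to $t=0$.

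For $k>2$, assume $\|\zeta\|_k\le(1+t)^{-5/4}$. Then (30) gives $\|\zeta\|_k^2\le C_k(1+t)^{-11/4}$. This improves the assumption for $t\ge t_k$, with $t_k$ independent of $T$ and $E$. ∎

## 6. Proof of the Theorem

**The background.** Point vortices of circulation $\pm\Gamma$ at $\pm1$ generate, in their moving frame, the field $v^0$ given by
$$\overline{v^0}(z)=-\frac{i\Gamma}\pi\Big(\frac14+\frac1{z^2-1}\Big).$$
It vanishes at $i\sqrt3$, where its gradient is $\lambda\operatorname{diag}(-1,1)$ with $\lambda=\sqrt3\,\Gamma/(8\pi)$. Since $|z^2-1|\ge1+y^2$ for $y\ge1$,
$$v^0_2\ge\frac\Gamma\pi\Big(\frac14-\frac1{1+y^2}\Big)>0\qquad\text{for }y>\sqrt3.$$

For $(D,\mathsf c)$ as in Proposition 6, put $v=\Lambda u[1_{D_t}]+(0,\mathsf c)$. On $y\ge1$, the difference $v-v^0$ and its gradient are $O(\varepsilon_0\lambda)$, and $|v_1|\le C\lambda|z|^{-2}$.

We may therefore fix absolute constants $r_1,c_1$, then $r_2\ll r_1$, then $\varepsilon_0\ll r_2$, with the following property. Whenever $z_0(t)=(0,\sqrt3+q(t))$ is continuous and $|q|\le r_2$, the field
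$$V(z,t)=v(z_0+z,t)-v(z_0,t)\tag{31}$$
is $\lambda$-admissible. Next fix $\Gamma$, and hence $\lambda$, large. Take $\varepsilon$ and $\delta_*$ from Proposition 6. Finally take $B_0$ large.

**The coupled problem.** Fix $T$. Given $(F,f,m,E)\in\mathcal K\times\mathcal B_T$, construct $v$ from $E$. Consider the equation
$$\dot q=v_2(z_0,t)-u_2[\hat m](0)+u_2[\hat m](-z_0).\tag{32}$$
For $|q|\le r_2$, the last two terms and their $q$-derivatives are $O(1)$. So the right side has $q$-derivative at least $\lambda/2$, and it has the sign of $q$ at $q=\pm r_2$. Exactly one solution therefore stays in $[-r_2,r_2]$ for all $t\ge0$. By uniqueness and compactness, it depends continuously on the data.

Define $V$ by (31), and let $(F_+,f_+,m_+)=\mathcal T_V(F,f,m)$. With $m^\circ=m_+1_{\{y>-1/2\}}$, put
$$E_+(\cdot,t)=\psi(T-t)\,\Pi_t\big(u[m^\circ](-z_0)-u[m^\circ](\,\cdot-z_0)\big).$$
Here $\Pi_t$ is the radial retraction of $C(\overline{\mathbb D})$ onto the ball of radius $\mathsf e(t)$.

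This defines a continuous self-map of $\mathcal K\times\mathcal B_T$. Its image is relatively compact, by Proposition 4 and because the fields $E_+$ are equicontinuous. The Schauder–Tychonoff theorem gives a fixed point.

At the fixed point, Proposition 5 gives $m^\circ=\hat m=m=1_{\Omega_t}$. On bounded subsets of $\{y\le-1\}$, cancellation with the mirror image gives
$$|\nabla u[m]|\le C\int_{\Omega_t}x(1+|z|)^{-3}.$$
By (19), the argument of $\Pi_t$ has norm at most $C\lambda|\Omega_0|^{1/2}(1+t)^{-3}$. This is less than $\mathsf e(t)$ when $B_0$ is large. So the retraction is inactive, and
$$E=u[m](-z_0)-u[m](\,\cdot-z_0)\qquad\text{for }t\le T-1.\tag{33}$$

**Removing $T$.** All the bounds above are uniform in $T$. Along a sequence $T\to\infty$, the states, $q$, $E$, $\mathsf c$ and the radial functions of $D_t$ converge locally uniformly in time. The limiting background $V$ is admissible. By the joint continuity in Proposition 4, the limiting state is a fixed point of $\mathcal T_V$. Proposition 5 therefore applies to it, and (32) and (33) hold for all $t\ge0$.

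Set
$$W(z,t)=v(z,t)-u[m](z-z_0)+u[m](-z_0).$$
By (33), $D_t$ is transported by $W$. By (32), $\dot z_0=W(z_0)$. Since $W(z_0+z)-W(z_0)=U(z)$, the set $z_0+\Omega_t$ is also transported by $W$. So are the two mirror images.

The field $W$ is the Biot–Savart velocity of these four patches, plus a vertical vector depending only on time. A time-dependent vertical translation removes that vector and gives a solution of the Euler equations in $\mathbb R^2$. It is the unique Yudovich solution with its initial data. We rename the translated domains $D_t$ and $\Omega_t$.

The four patches are simply connected and have disjoint closures. The boundary $\partial\Omega_0$ is $C^\infty$ by Proposition 5. The boundary $\partial D_t$ is of class $H^k$ for $t\ge t_k$, and the velocity induced by the other three patches is smooth in space near it. Persistence of patch regularity [2, 4], applied backward in time, gives $\partial D_0\in C^\infty$.

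The bounds (1) are invariant under vertical translations, so they follow from Proposition 5. ∎
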